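# Reduction to depth zero for wild covers of $p$-adic Chevalley groups over $\overline{\mathbb Z}[\frac1p]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\widetilde G$ be the $n$-fold metaplectic cover of a split, simply connected, almost simple group over a non-archimedean local field with residue field $k$ of characteristic $p$. We impose no condition on $n$ or $p$. To each genuine irreducible representation of the pro-$p$ part of the covering torus we attach a direct factor of the category of smooth $\overline{\mathbb Z}[\frac1p]$-representations of $\widetilde G$. We show that this factor is equivalent to a category of depth-zero representations of a tame cover of a reductive group over $k((t))$. That group may be disconnected, in which case a $2$-cocycle may intervene.

When $n$ is a power of $p$, we obtain a local Shimura correspondence between a block of $\widetilde G$ and the entire depth-zero category of a linear group. It includes supercuspidal representations and holds in every characteristic other than $p$.

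## 1. Introduction

Let $F$ be a non-archimedean local field with residue field $k$ of characteristic $p$, containing a group $\mu_n$ of roots of unity of order $n$. Let $\mathbf G$ be a split, simply connected, almost simple group, and $\widetilde G$ the $n$-fold metaplectic cover of $\mathbf G(F)$. Write $n=dm$, with $d$ a power of $p$ and $m$ prime to $p$. The cover is *tame* if $d=1$ and *wild* otherwise. We call a representation *genuine* if $\mu_d$ acts through a faithful character.

The local Shimura correspondence is the expectation that genuine representations are governed by a linear group. For wild covers, equivalences of categories of this kind have, to our knowledge, appeared only for $n=2$ and complex coefficients. In rough terms, we prove the following.

**Main result (Take 1).** *For all $n$ and $p$, the genuine principal series of $\widetilde G$ over $\overline{\mathbb Z}[\frac1p]$ lie in a product of direct factors, each equivalent to a possibly twisted depth-zero category of a group over $k((t))$. At least one factor is equivalent to the full depth-zero category of an $m$-fold cover of a split semisimple group. If $n$ is a power of $p$, this group is linear, and its Langlands dual is the dual group of $\widetilde G$.*

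The strategy comes from Dat and Fintzen [DF26], who treat linear groups and build on [Da18]. They cut out a subcategory by idempotents on the Bruhat–Tits building and describe it by coefficient systems. They then transport these systems to the building of a twisted Levi subgroup, using a coherent family of Heisenberg–Weil representations as a kernel.

For a wild cover, Yu's characters and the twisted Levi subgroup both need replacing. Instead of the characters we use representations of pro-$p$-groups that have invariant vectors under two opposite unipotent subgroups. Instead of the twisted Levi subgroup we use the image of a purely inseparable isogeny. For $E_8$ this image is $E_8(k((t^d)))\subset E_8(k((t)))$. It has no counterpart in $\mathbf G(F)$, but a coefficient system sees only its finite reductive quotients, and these do occur in $\widetilde G$.

**Parameters.** Let $T^+$ be the Sylow pro-$p$-subgroup of the preimage of the maximal pro-$p$-subgroup of a split maximal torus. Our parameters are the genuine irreducible smooth representations $\tau$ of $T^+$. Put $E=k((t))$. To $\tau$ we attach:

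- a set $\Psi$ of affine roots, read off from the central character of $\tau$, whose gradients form a root system $\Phi_\tau$;
- a split reductive group $\mathbf H$ whose roots are rescalings of those in $\Phi_\tau$;
- a group $H\subset\mathbf G(E)$ containing $\mathbf H(E)$ as a normal subgroup of finite index, and its preimage $\widetilde H$ in the tame $m$-fold cover of $\mathbf G(E)$;
- a central extension $\widehat H$ of $\widetilde H$ by $\overline{\mathbb Z}[\frac1p]^\times$, pulled back from a discrete quotient $\Omega$.

We write $\mathrm{Rep}^0_R(\widehat H)$ for the category of depth-zero representations on which each scalar acts by its inverse.

**Main result (Take 2).** *Let $R$ be a commutative $\overline{\mathbb Z}[\frac1p]$-algebra.*

1. *Each $\tau$ defines a direct factor $\mathrm{Rep}^\tau_R(\widetilde G)$ of $\mathrm{Rep}_R(\widetilde G)$. Parameters that are conjugate under the normalizer of the torus give the same factor, and non-conjugate ones give orthogonal factors. This factor contains the principal series induced from any representation whose restriction to $T^+$ is a sum of isotypic components of conjugates of $\tau$.*
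2. *There is an equivalence $\mathcal I:\mathrm{Rep}^0_R(\widehat H)\to\mathrm{Rep}^\tau_R(\widetilde G)$, compatible with the actions of $\mu_m$. For $x$ in the standard apartment and $\rho$ a depth-zero representation of $\widehat H_x$ as in 3.1.1,*
$$\mathcal I\big(\mathrm{ind}_{\widehat H_x}^{\widehat H}\rho\big)\simeq\mathrm{ind}_{S_x}^{\widetilde G}(\eta_x\otimes\rho).$$
*Here $\eta_x$ is the representation of 2.1.2 and $S_x$ is its stabilizer.*
3. *If $H=\mathbf H(E)$, the extension $\widehat H$ splits, so the source of $\mathcal I$ is $\mathrm{Rep}^0_R(\widetilde H)$. There is always a $\tau$ for which this holds and $\Phi_\tau$ is the full root system.*

Some comments on the proofs and the scope are in order.

- Part 1 is Theorem 2.4.4. It rests on an intertwining formula (2.2.2) and on a single computation with the Hilbert symbol (2.3.2).
- Parts 2 and 3 are Theorem 3.1.1. The kernel is constructed in Section 3.3 without using Weil representations, so $p=2$ needs no separate treatment.
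- The parameter $\tau$ may have any depth, and $n=1$ is allowed.
- We do not claim that our factors exhaust the genuine representations. We do not determine the class of $\widehat H$ when $H\neq\mathbf H(E)$, and we do not treat non-split or non-simply connected groups.

We now compare with earlier work.

- For tame covers, Savin [Sa88, Sa04] identified the genuine Iwahori–Hecke algebra with that of a linear group. See also [GG18], [Wa24] for other principal series, and [HW09] for depth-zero supercuspidal representations.
- Wild double covers are treated by Loke–Savin [LS10], Takeda–Wood [TW18], Karasiewicz [Ka21] and Karasiewicz–Takeda [KT25]. The last of these is the closest predecessor of our result. Types for covers of split tori are studied in [KT26].
- For $n=1$, the principal series part over $\mathbb C$ goes back to Roche [Ro98], under restrictions on $p$.
- Lemma 2.1.1 is due to Dat [Da09, §2] and Crisp–Meir–Onn [CMO19]. Lemma 2.4.2 is a form of the support projection of Meyer–Solleveld [MS10]. Proposition 3.2.1 is a form of a theorem of H. Wang [Wa17] and Lanard [La21], and its proof is close in spirit to [BS20]. We include proofs in order to cover our groups.

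### 1.1 Notation

- We write $\mathcal O\supset\mathfrak p=\varpi\mathcal O$, $q=|k|$, $v$ for the valuation, and $\mathcal U=1+\mathfrak p$. The $n$-th Hilbert symbol $(\,,)$ takes values in $\mu_d$ if one argument is in $\mathcal U$, and in $\mu_m$ if one is in $\mu_{q-1}$. By class field theory there is $\omega_0\in\mathcal U$ with $(a,\omega_0)=\zeta_0^{v(a)}$ for all $a$, where $\zeta_0$ generates $\mu_d$.

- $\mathbf T$ is a split maximal torus, with roots $\Phi$, cocharacter lattice $Y$ and Weyl group $W$. Let $Q$ be the invariant quadratic form on $Y$ with value $1$ on short coroots. Its bilinear form satisfies $B_Q(\alpha^\vee,y)=Q(\alpha^\vee)\langle\alpha,y\rangle$. Put
$$d_\alpha=d/\gcd(d,Q(\alpha^\vee)),\qquad Y_d=\{y\in Y: B_Q(y,Y)\subset d\mathbb Z\}.$$

- The root homomorphisms lift canonically to $u_\alpha:F\to\widetilde G$, and the lifts satisfy Steinberg's relations [Ma69]. Put $w_\alpha(a)=u_\alpha(a)u_{-\alpha}(-a^{-1})u_\alpha(a)$ and $h_\alpha(a)=w_\alpha(a)w_\alpha(-1)$. Then $w_\alpha(a)=w_\alpha(-a)^{-1}=w_{-\alpha}(-a^{-1})$, and
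$$h_\alpha(a)h_\alpha(b)=(a,b)^{Q(\alpha^\vee)}h_\alpha(ab),\qquad [y(a),y'(b)]=(a,b)^{B_Q(y,y')},\tag{1}$$
the commutator being that of any lifts. The groups $\widetilde T_0\subset\widetilde T\subset\widetilde N$ are the preimages of $\mathbf T(\mathcal O)$, $\mathbf T(F)$ and its normalizer. An element $\delta$ of the adjoint torus acts on $\widetilde G$, trivially on $\mu_n$, by $u_\alpha(a)\mapsto u_\alpha(\alpha(\delta)a)$.

- The building is a simplicial complex with standard apartment $\mathcal A=Y\otimes\mathbb R$. The letters $x,y,z$ denote points or the facets containing them, and $x\le y$ means that $x$ lies in the closure of the facet $y$. The stabilizer $\widetilde G_x$ fixes the facet $x$ pointwise. We let $K_x$ be the Sylow pro-$p$-subgroup of the preimage of $\mathbf G(F)_{x,0+}$.

- For an affine root $\psi=\alpha+j$, put $U_\psi=u_\alpha(\mathfrak p^j)$. A positive system gives unipotent groups $U=U^+$ and $U^-$. For $x\in\mathcal A$ we have $K_x=U_x^-T^+U_x$, where $U^\pm_x=U^\pm\cap K_x$. The positive system is *adapted to* $(x,z)$ if $\alpha(z-x)\ge0$ for all $\alpha>0$. Then $U_x\subset U_z$ and $U_z^-\subset U_x^-$.

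- Put $R_0=\overline{\mathbb Z}[\frac1p]\subset\mathbb C$. Finitely generated projective $R_0$-modules are free, and $R_0^\times$ is divisible. An irreducible smooth representation $\xi$ of a pro-$p$-group $K$ is defined over $R_0$, as is its idempotent $e_\xi$, and $e_\xi X=\xi\otimes\mathrm{Hom}_K(\xi,X)$ for every smooth $R_0K$-module $X$. Multiplicities and isomorphism classes can therefore be computed over $\mathbb C$. We write $e_K$ for the idempotent of the trivial representation.

## 2. From the covering torus to subcategories

In Sections 2.1 to 2.3 the coefficients are complex.

### 2.1 Iwahori decompositions

**2.1.1 Lemma.** *Let $K$ be a pro-$p$-group with closed subgroups $U^-,L,U^+$ such that $L$ normalizes $U^\pm$ and the product map $U^-\times L\times U^+\to K$ is bijective. For $\tau$ an irreducible representation of $L$, put $I_K^\pm(\tau)=\mathrm{Ind}_{LU^\pm}^K\tau$.*

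*Then $I_K^+(\tau)$ and $I_K^-(\tau')$ are disjoint unless $\tau\simeq\tau'$. In that case they share exactly one irreducible constituent $\eta=\eta_K(\tau)$, which has multiplicity one in both. We have $\eta^{U^\pm}\simeq\tau$, and $e_{U^\mp}$ maps $\eta^{U^\pm}$ bijectively to $\eta^{U^\mp}$.*

*Proof.* There is a single double coset in $LU^-\backslash K/LU^+$, so $\mathrm{Hom}_K(I^+_K(\tau),I^-_K(\tau'))=\mathrm{Hom}_L(\tau,\tau')$. With Frobenius reciprocity, this gives all but the last claim. The $U^\mp$-translates of $\eta^{U^\pm}$ span $\eta$, so $e_{U^\mp}\eta^{U^\pm}=\eta^{U^\mp}$. ∎

Thus $\eta_K(\tau)$ is the only irreducible representation that has $\tau$ in its invariants under one of $U^\pm$ and non-zero invariants under the other.

**2.1.2** *The representations $\eta_x$.* For $x\in\mathcal A$, put $\eta_x(\tau)=\eta_{K_x}(\tau)$. Let $\alpha$ be a simple root. Then $K_x=V_x^-K_x^\alpha V_x^+$, where $K_x^\alpha$ is generated by $T^+$ and the root subgroups of $K_x$ for $\pm\alpha$, and $V_x^\pm$ collects the other positive and negative roots. Put $\eta_x^\alpha=\eta_{K_x^\alpha}(\tau)$.

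Apply the lemma to this decomposition and to $\eta_x^\alpha$. The resulting representation has $\tau$ as its invariants under $U_x^\pm$. The same holds for the groups $U'^\pm_x$ of the positive system reflected by $s_\alpha$. We conclude:

- $\eta_x(\tau)$ does not depend on the positive system, so ${}^\nu\eta_x(\tau)\simeq\eta_{\nu x}({}^\nu\tau)$ for $\nu\in\widetilde N$;
- its invariants under $V_x^\pm$ form the representation $\eta_x^\alpha$;
- $e_{U'_x}$ maps its $U_x$-invariants bijectively to its $U'_x$-invariants.

An element $u\in U^\pm\cap\widetilde G_x$ normalizes $T^+U_x^\pm$ and acts trivially on the quotient $T^+$. Hence
$$({}^u\eta_x(\tau))^{U_x^\pm}\simeq\tau\qquad\text{for }u\in U^\pm\cap\widetilde G_x.\tag{2}$$

We now fix a genuine $\tau$. We write $\eta_x=\eta_x(\tau)$, $S_x$ for its stabilizer in $\widetilde G_x$, and $N_\tau$ for the stabilizer of $\tau$ in $\widetilde N$.

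### 2.2 Intertwining

**2.2.1 Lemma.** *Take a positive system adapted to $(x,z)$. Let $\xi$ and $\xi'$ be irreducible representations of $K_x$ and $K_z$ with $\tau\subset\xi^{U_x^-}$ and $\tau'\subset\xi'^{\,U_z}$. Then $\mathrm{Hom}_{K_x\cap K_z}(\xi,\xi')\ne0$ if and only if $\tau'\simeq\tau$, $\xi\simeq\eta_x$ and $\xi'\simeq\eta_z$. In that case this space has dimension one.*

*Proof.* Put $L=K_x\cap K_z=U_z^-T^+U_x$. Since $K_x=T^+U_x^-L$ and $K_z=T^+U_zL$, we have
$$I^-_{K_x}(\tau)|_L=I_L^-(\tau),\qquad I^+_{K_z}(\tau')|_L=I^+_L(\tau').\tag{3}$$
So a common constituent forces $\tau'\simeq\tau$. It must be $\eta_L(\tau)$, which occurs once in each of these representations. It does occur in $\eta_x$: every constituent of $\eta_x|_L$ lies in $I_L^-(\tau)$, and one of them has non-zero $U_x$-invariants. Likewise it occurs in $\eta_z$. The lemma follows. ∎

If $x\le y$, then $K_x$ is normal in $K_y$, and the lemma shows that $\eta_x$ occurs once in $\eta_y$. Viewing it as a subspace, Clifford theory gives
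$$\eta_y=\mathrm{Ind}_{S_x\cap K_y}^{K_y}\eta_x.\tag{4}$$

**2.2.2 Proposition.** *Let $x,y\in\mathcal A$ and $g\in\widetilde G$. Suppose that $\eta_x$ and ${}^g\eta_y(\tau')$ have a common constituent on $K_x\cap K_{gy}$. Then, for some positive system,*
$$g=\bar u\,u\,\nu,\qquad \nu\in\widetilde N,\quad{}^\nu\tau'\simeq\tau,\quad\bar u\in S_x\cap U^-,\quad u\in S_{\nu y}\cap U.$$

*Proof.* Choose chambers $C\ge x$ and $C'\ge y$ in $\mathcal A$. By the Iwahori–Bruhat decomposition, $g\in K_CK_D\nu$ with $\nu\in\widetilde N$ and $D=\nu C'$. Choose generic points of $C$ and $D$ close to $x$ and $\nu y$. The positive system adapted to these points is also adapted to $(x,\nu y)$, and $K_CK_D=U_C^-U_DT^+$.

After changing $\nu$ by an element of $T^+$, we have $g=\bar uu\nu$ with $\bar u\in U^-\cap\widetilde G_x$ and $u\in U\cap\widetilde G_{\nu y}$. The hypothesis says that ${}^{\bar u^{-1}}\eta_x$ and ${}^u\eta_{\nu y}({}^\nu\tau')$ have a common constituent on $K_x\cap K_{\nu y}$. Now apply (2) and Lemma 2.2.1. ∎

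### 2.3 Integral affine roots

**2.3.1** *Definition.* For $\alpha\in\Phi$ put
$$Z_\alpha=\{\omega\in\mathcal U:(a,\omega)^{Q(\alpha^\vee)}=1\text{ for all }a\in\mathcal O^\times\}.$$
For $a\in F^\times$ and $\omega\in\mathcal O^\times$, formula (1) gives
$$h_{\alpha,a}(\omega):=w_\alpha(\omega a)w_\alpha(a)^{-1}=(a,\omega)^{Q(\alpha^\vee)}h_\alpha(\omega).$$
On $Z_\alpha$, the map $h_{\alpha,a}$ depends only on $v(a)$, and by (1) it is a homomorphism to the center of $T^+$.

We call $\alpha+j$ *integral* if $\tau$ is trivial on $h_{\alpha,\varpi^j}(Z_\alpha)$, and we let $\Psi$ be the set of integral affine roots. Since $h_{-\alpha,a}(\omega)=h_{\alpha,-1/a}(\omega^{-1})$, we have $\Psi=-\Psi$.

**2.3.2 Proposition.** *Let $\psi=\alpha+j$ vanish at $x$. Then $S_x\cap U_\psi$ is $U_\psi$ if $\psi\in\Psi$, and $U_{\psi+1}$ otherwise.*

*Proof.* Take $\alpha$ simple. By 2.1.2, an element of $U_\psi$ lies in $S_x$ if and only if it fixes $\eta=\eta_x^\alpha$. Let $A\subset U_\psi/U_{\psi+1}\simeq k$ be the stabilizer of $\eta$. Since $h_\alpha(\mu_{q-1})$ centralizes $T^+$, the group $A$ is stable under multiplication by squares. Every element of $k$ is a sum of squares, so $A$ is $0$ or $k$.

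Put $\bar U=U_{1-\psi}$, $K=\bar UT^+U_{\psi+1}$, $K'=\bar UT^+U_\psi$ and $\eta'=\eta_{K'}(\tau)$. Let $c$ and $c'$ be the scalars by which $e_{\bar U}e_{U_{\psi+1}}$ acts on $\eta^{\bar U}$ and $e_{\bar U}e_{U_\psi}$ acts on $\eta'^{\,\bar U}$. They are non-zero by Lemma 2.1.1. We compute $c'-c/q$ in two ways.

Exactly one irreducible summand of $\eta'|_K$ has non-zero $\bar U$-invariants. It is not killed by $e_{U_\psi}$, so it is $\eta$. If $u\notin A$, then $e_{\bar U}$ kills $u\eta$. The group $A$ acts on $\eta^{U_{\psi+1}}\simeq\tau$ by a character, which is trivial because $e_{U_\psi}\eta\neq0$. Hence $c'=|A|c/q$. So $A\ne0$ if and only if $c'-c/q\neq0$.

On the other hand, for $\omega=1+ab\in\mathcal U$ and $a\ne0$, Steinberg's relations give
$$u_\alpha(a)u_{-\alpha}(b)=u_{-\alpha}(b/\omega)\,h_{\alpha,a/\omega}(\omega)\,u_\alpha(a/\omega).$$
Apply this to the two middle factors of $e_{\bar U}e_{U_\psi}e_{\bar U}e_{U_\psi}$. It shows that $c'$ is the average of $\tau(h_{\alpha,a/\omega}(\omega))$ over $(a,b)\in\mathfrak p^j\times\mathfrak p^{1-j}$. Likewise $c$ is the average over $\mathfrak p^{j+1}\times\mathfrak p^{1-j}$.

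Thus $c'-c/q$ is the contribution of the locus $v(a)=j$. There we use $a'=a/\omega$ and $\omega$ as variables, and obtain a positive multiple of
$$\int_{\mathcal U}\int_{\varpi^j\mathcal O^\times}\tau\big((a',\omega)^{Q(\alpha^\vee)}h_\alpha(\omega)\big)\,da'\,d\omega .$$
The inner integral vanishes unless $\omega\in Z_\alpha$. What remains is a positive multiple of the integral over $Z_\alpha$ of the character $\tau\circ h_{\alpha,\varpi^j}$. It is non-zero exactly when $\psi\in\Psi$. ∎

**2.3.3 Corollary.**

1. *For each positive system, $S_x\cap U=\prod_{\alpha>0}(S_x\cap u_\alpha(F))$, in a suitable order.*
2. *For $x\le y$, the group $S_x\cap K_y$ is generated by $K_x$ and the $U_\psi$ with $\psi\in\Psi$ and $\psi(x)=0<\psi(y)$.*
3. *The group $S_x$ is generated by $K_x$, $N_\tau\cap\widetilde G_x$ and the $U_\psi$ with $\psi\in\Psi$ and $\psi(x)=0$.*
4. *If $g$ carries $(x,\eta_x)$ to $(x',\eta_{x'})$, then $g\in N_\tau S_x$.*

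*Proof.* Let $u\in S_x\cap U$ and let $\alpha$ be simple. Write $u=u_1u_2$, with $u_1\in u_\alpha(F)$ and $u_2$ a product over the other positive roots. The $V_x^+$-invariants of ${}^u\eta_x$ form the representation ${}^{u_1}\eta_x^\alpha$. So $u_1$ fixes $\eta_x^\alpha$, and therefore $u_1$ and $u_2$ lie in $S_x$. Now $u_2$ lies in the unipotent group of the reflected positive system. Repeating along a reduced expression of the longest element proves 1.

Part 2 follows, because $K_y=K_xU_y$ for a positive system adapted to $(x,y)$.

For the rest, write $g=\bar uu\nu$ as in Proposition 2.2.2, with $\bar u\in S_{x'}$ and $u\in S_{\nu x}$. Then $x'=gx=\bar u\nu x$, so $\nu x=x'$. This proves 4. Together with 1, it also proves 3. ∎

**2.3.4** *The shape of $\Psi$ and $N_\tau$.* The group $N_\tau$ preserves $\Psi$ and contains $\widetilde T_0$. If $y\in Y_d$, then $y(\varpi)$ centralizes $T^+$. Conversely, the lifts of $y'(\omega_0)$ to $T^+$ are central there for all $y'\in Y$. By (1), a lift of $y(\varpi)$ therefore fixes $\tau$ only if $y\in Y_d$.

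If $\alpha+v(a)\in\Psi$, then $w_\alpha(a)\in S_x$ for $x$ on the corresponding wall, so $w_\alpha(a)\in N_\tau$. Let $N^a$ be the normal subgroup of $N_\tau$ generated by $\widetilde T_0$ and these elements. Put $\Omega=N_\tau/N^a$, and let $W_\tau$ be the image of $N_\tau$ in $W$.

It follows that $\Psi$ is stable under its own reflections, so its gradients form a root system $\Phi_\tau$. The character $\omega\mapsto(\varpi,\omega)^{Q(\alpha^\vee)}$ of $Z_\alpha$ has order $d_\alpha$, as one sees on $\omega_0$. Choose $o\in Y\otimes\mathbb Q$ at which integral affine roots above a basis of $\Phi_\tau$ all vanish. Then $\alpha(o)\in\mathbb Z$ for $\alpha\in\Phi_\tau$, and
$$\Psi=\{\alpha-\alpha(o)+d_\alpha i:\ \alpha\in\Phi_\tau,\ i\in\mathbb Z\}.\tag{5}$$

The groups $h_\alpha(Z_\alpha)$, for $\alpha$ simple, generate an open central subgroup of $T^+$. It meets $\mu_d$ trivially, since the simple coroots form a basis of $Y$. So some genuine $\tau$ is trivial on it, and we call such a $\tau$ *basic*. For basic $\tau$ we have $\Phi_\tau=\Phi$ and $W_\tau=W$, and we may take $o=0$.

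### 2.4 Systems of idempotents

**2.4.1** *Consistent systems.* Let $\Gamma$ be a locally profinite group with a continuous homomorphism to the points of $\mathbf G$ over some local field. Suppose that it preserves a convex subcomplex $\Sigma$ of the building. A *consistent system* is a $\Gamma$-equivariant family of idempotents $e_\sigma$ in the Hecke algebra of $\Gamma$ over $R_0$, indexed by the facets of $\Sigma$. Each $e_\sigma$ is supported on an open pro-$p$-subgroup of $\Gamma_\sigma$, and we require
$$e_xe_y=e_ye_x=e_y\ \text{ for }x\le y,\qquad e_xe_ze_y=e_xe_y\ \text{ for }z\in[x,y].\tag{6}$$

For a point $x$ and a facet $\sigma$, let $\sigma_x\geq\sigma$ be the facet that one enters on moving from $\sigma$ towards $x$. By (6),
$$e_xe_\sigma=e_xe_{\sigma_x},\qquad e_\sigma e_x=e_{\sigma_x}e_x.\tag{7}$$

We describe the fibers of $\sigma\mapsto\sigma_x$. Let $\upsilon$ be in the image, and work in an apartment containing $\upsilon$ and $x$. Every wall containing $\upsilon$ contains $x$, so $x$ has barycentric coordinates with respect to $\upsilon$. The fiber over $\upsilon$ consists of the faces of $\upsilon$ containing all vertices at which the coordinate of $x$ is $\le0$.

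If $x\in\upsilon$, this is the set of all faces of $\upsilon$. Otherwise it is the set of faces containing a fixed non-empty proper face, and its chain complex is acyclic. Grouping terms by fibers and using (7) gives the following.

**2.4.2 Lemma.** *For a finite convex subcomplex $\Sigma_0$ of $\Sigma$, put $e(\Sigma_0)=\sum_{\sigma\subset\Sigma_0}(-1)^{\dim\sigma}e_\sigma$. Then $e(\Sigma_0)e_x=e_x=e_xe(\Sigma_0)$ for all $x\in\Sigma_0$.* ∎

The building is exhausted by finite convex subcomplexes, for example the fixed-point sets $\Sigma_i$ of the principal congruence subgroups of $\mathbf G(\mathcal O)$.

**2.4.3** *The system attached to $\tau$.* For a facet $\sigma$, let $\Xi_\sigma$ be the set of irreducible representations $\xi$ of $K_\sigma$ such that $(\sigma,\xi)$ is $\widetilde G$-conjugate to some $(x,\eta_x)$ with $x\subset\mathcal A$. This set is finite, because the $\widetilde N$-orbit of $\tau$ is finite. Put $e_\sigma=\sum_{\xi\in\Xi_\sigma}e_\xi$.

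**Proposition.** *The $e_\sigma$ form a consistent system.*

*Proof.* The first identity in (6) follows from (4). For the second, let $\xi\in\Xi_x$ and $\xi'\in\Xi_y$. We must show that $e_\xi e_ze_{\xi'}=e_\xi e_{\xi'}$.

We have $K_z=(K_z\cap K_x)(K_z\cap K_y)$. So if $e_\xi e_{\xi'}=0$, then $e_\xi ge_{\xi'}=0$ for all $g\in K_z$, and we are done.

Otherwise $\xi$ and $\xi'$ have a common constituent on $K_x\cap K_y$. By Proposition 2.2.2 we may conjugate so that $x,y\in\mathcal A$, $\xi=\eta_x$ and $\xi'=\eta_y$. Take a positive system adapted to $(x,y)$. Let $\zeta$ be an irreducible representation of $K_z$ with $e_\xi e_\zeta e_{\xi'}\neq0$. By (3), applied to $(x,z)$ and to $(z,y)$, it contains $\tau$ in its invariants under both $U_z^-$ and $U_z$. So $\zeta=\eta_z$. Summing over all $\zeta$ gives $e_\xi e_{\xi'}=e_\xi e_{\eta_z}e_{\xi'}=e_\xi e_ze_{\xi'}$. ∎

**2.4.4 Theorem.** *Let $\mathrm{Rep}_R^\tau(\widetilde G)$ be the category of smooth representations $V$ with $V=\sum_xe_xV$. It has the properties stated in part 1 of the main result.*

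*Proof.* Let $J$ be an open pro-$p$-subgroup of the preimage of $\mathbf G(\mathcal O)$. By Lemma 2.4.2, the $e(\Sigma_i)e_J$ form an increasing sequence of commuting idempotents in the complex Hecke algebra of $(\widetilde G,J)$. This algebra is noetherian by Bernstein's theorem [Be84], which includes finite central extensions. So the sequence is eventually constant. As it is defined over $R_0$, the same holds over $R$.

Hence $\lim_ie(\Sigma_i)$ acts on every smooth $V$. It is a projector with image $\sum_xe_xV$ and kernel $\bigcap_x\ker e_x$, and both are $\widetilde G$-stable. So $\mathrm{Rep}_R^\tau(\widetilde G)$ is a direct factor. The sets $\Xi_\sigma$ depend only on the orbit of $\tau$, and orthogonality follows from Proposition 2.2.2.

Let $\pi$ be a representation of $\widetilde T$ as in the statement, and let $V$ be the part of $\mathrm{Ind}_{\widetilde TU}^{\widetilde G}\pi$ killed by all $e_x$. If $V\ne0$, evaluation at $1$ is non-zero on some $\tau'$-isotypic vector $f\in V$, with $\tau'$ conjugate to $\tau$. This vector is fixed by $U_x^-$ for a suitable $x$, and $(e_{U_x}f)(1)=f(1)\neq0$. By Lemma 2.1.1, $f$ has a non-zero component of type $\eta_x(\tau')\in\Xi_x$. This is a contradiction. ∎

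### 2.5 The group $H$

**2.5.1** *The connected group.* Let $\alpha,\beta\in\Phi_\tau$ be non-proportional. Apply Corollary 2.3.3(1) at $o$ to the commutator of $u_\alpha(\varpi^{-\alpha(o)})$ and $u_\beta(\varpi^{-\beta(o)})$. We find that, in Chevalley's commutator formula, the constant attached to a root $i\alpha+j\beta\notin\Phi_\tau$ vanishes in $k$. So $\Phi_\tau$ is $p$-closed, and it is the root system of a connected reductive subgroup $\mathbf G_\tau\supset\mathbf T_k$ of $\mathbf G_k$ [MT11, Thm. 13.6].

Let $\mathbf H$ be the split $k$-group with cocharacter lattice $Y_d$, coroots $d_\alpha\alpha^\vee$ and roots $\alpha/d_\alpha$, for $\alpha\in\Phi_\tau$. The inclusion $Y_d\subset Y$ has $p$-power index and is a $p$-morphism of root data. By the isogeny theorem [SGA3, XXIII.4.1], it comes from an isogeny $\mathbf H\to\mathbf G_\tau$ with infinitesimal kernel, which raises root coordinates to the power $d_\alpha$.

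Compose this isogeny with conjugation by $t^{-o}$, a point of the adjoint torus of $\mathbf G_\tau$. We get an injection $\mathbf H(E)\to\mathbf G(E)$, and we identify $\mathbf H(E)$ with its image. Its root groups are the $u_\alpha(t^jE^{d_\alpha})$ with $\alpha+j\in\Psi$, where $E^{d_\alpha}$ is the subfield of $d_\alpha$-th powers.

**2.5.2** *The cover and the component group.* Identify $F^\times/\mathcal U$ with $k^\times t^{\mathbb Z}$ by $\varpi\mapsto t$. Modulo $\mu_d$, the Hilbert symbol is a tame symbol. It therefore defines a symbol on $E$, and a central extension of $\mathbf G(E)$ by $\mu_m$. Let $N^\flat$ be the preimage in this extension of the $k[t^{\pm1}]$-points of the normalizer of $\mathbf T$.

Matsumoto's presentation of $\widetilde N$ [Ma69] shows that $\widetilde N/T^+$ depends only on the group $F^\times/\mathcal U$, the class of $-1$ in it, and the tame symbol. So there is an isomorphism $\widetilde N/T^+\simeq N^\flat$ that matches the elements $w_\alpha(a)$. It respects the actions on $\mathcal A$ and on the groups $U_\psi/U_{\psi+1}\simeq k$.

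Let $N_\tau^\flat$ be the image of $N_\tau$. It preserves $\Psi$ and $Y_d$, so it normalizes $\mathbf H(E)$. Let $H\subset\mathbf G(E)$ be generated by $\mathbf H(E)$ and the image of $N^\flat_\tau$, and let $\widetilde H$ be its preimage in the cover. By 2.3.4, $H/\mathbf H(E)=W_\tau/W(\Phi_\tau)$.

**2.5.3** *The building of $H$.* Identify the standard apartment of the extended building of $\mathbf H(E)$ with $\mathcal A$, taking $o$ as origin. By (5), its affine roots become positive multiples of the elements of $\Psi$. The inclusion in $\mathbf G(E)$ respects the actions on $\mathcal A$ and sends fixators into fixators. It therefore induces a map of buildings, which is injective because any two points lie in an apartment. Its image $\Sigma=H\cdot\mathcal A$ is a convex subcomplex of the building of $\mathbf G(E)$. We always use the facets of $\mathbf G$ on $\Sigma$.

Let $H_x^+$ be the unique lift to $\widetilde H$ of the pro-$p$-radical of the parahoric subgroup of $\mathbf H(E)$ at $x$. The following facts are Bruhat–Tits theory [BT72] for $\mathbf H(E)$, combined with $\widetilde H=\widetilde{\mathbf H(E)}N_\tau^\flat$.

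- The $e_{H_x^+}$ form a consistent system on $\Sigma$, since $H_z^+\subset H_x^+H_y^+$ for $z\in[x,y]$.
- Parts 2 to 4 of Corollary 2.3.3 hold with $H_x^+$, $\widetilde H_x$, $N_\tau^\flat$ and the trivial representation in place of $K_x$, $S_x$, $N_\tau$ and $\eta_x$.
- The quotient of $H$ by the subgroup generated by the parahoric subgroups is $\Omega$.

## 3. Equivalences of categories

### 3.1 Main result

In 3.3.3 we construct a central extension $\widehat\Omega$ of $\Omega$ by $R_0^\times$. Put $\widehat H=\widetilde H\times_\Omega\widehat\Omega$. Let $\mathrm{Rep}^0_R(\widehat H)$ be the category of smooth representations that are generated by their $H_x^+$-invariants, for $x\in\Sigma$, and on which each $c\in R_0^\times$ acts by $c^{-1}$.

**3.1.1 Theorem.** *There is an equivalence $\mathcal I:\mathrm{Rep}^0_R(\widehat H)\to\mathrm{Rep}^\tau_R(\widetilde G)$ commuting with $\mu_m$. If $x\in\mathcal A$ and $\rho$ is a representation of $\widehat H_x/H_x^+$ on which scalars act by their inverses, then $\eta_x\otimes\rho$ is naturally a representation of $S_x$, and*
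$$\mathcal I\big(\mathrm{ind}_{\widehat H_x}^{\widehat H}\rho\big)\simeq\mathrm{ind}_{S_x}^{\widetilde G}(\eta_x\otimes\rho).$$
*If $W_\tau=W(\Phi_\tau)$, in particular if $\tau$ is basic, then $H=\mathbf H(E)$ and $\widehat\Omega$ splits.*

### 3.2 Localization on the buildings

Take a consistent system for $(\Gamma,\Sigma)$. An equivariant coefficient system consists of $R$-modules $\mathcal V_\sigma$, transitive face maps $\partial:\mathcal V_\sigma\to\mathcal V_{\sigma'}$ for $\sigma'\le\sigma$, and a compatible smooth action of $\Gamma$. As in [DF26], it is called *Cartesian* if $\partial$ is an isomorphism onto $e_\sigma\mathcal V_{\sigma'}$ for all $\sigma'\le\sigma$.

**3.2.1 Proposition.** *The functor $V\mapsto(e_\sigma V)_\sigma$ is an equivalence from smooth representations with $V=\sum e_xV$ to Cartesian systems. A quasi-inverse is $\mathcal V\mapsto H_0(\Sigma,\mathcal V)$.*

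*Proof.* Let $\mathcal V$ be Cartesian, with chain complex $C=\bigoplus_\sigma\mathcal V_\sigma$, and fix a point $x$. We show that $\mathcal V_x\to e_xH_0(C)$ is bijective.

For a facet $\upsilon$, let $\ell(\upsilon)$ be the number of affine roots whose signs (in $\{+,0,-\}$) at $x$ and on $\upsilon$ differ, in an apartment containing both. The sign of an affine root on $\sigma_x$ is its sign on $\sigma$ if that is non-zero, and its sign at $x$ otherwise. So $\sigma'\le\sigma$ implies $\ell(\sigma'_x)\le\ell(\sigma_x)$, with equality only if $\sigma'_x=\sigma_x$. Thus $\ell(\sigma_x)$ defines a $\Gamma_x$-stable filtration of $C$.

By (7), $e_x$ kills $(1-e_{\sigma_x})\mathcal V_\sigma$. So $e_x\,\mathrm{gr}\,C=e_xC'$, where $C'=\bigoplus_\sigma e_{\sigma_x}\mathcal V_\sigma$ is a $\Gamma_x$-stable subcomplex of $\mathrm{gr}\,C$. By the Cartesian property, $C'$ is the sum over $\upsilon$ of $\mathcal V_\upsilon$ tensored with the chain complex of the fiber over $\upsilon$. By 2.4.1, its homology is $\mathcal V_x$, in degree $0$. This proves the claim.

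Now let $V=\sum e_xV$. The map $H_0(\Sigma,(e_\sigma V))\to V$ is surjective, and by the claim its kernel is killed by every $e_\sigma$. By Lemma 2.4.2, each vector of the source is fixed by some $e(\Sigma_0)$. So the kernel is zero. ∎

### 3.3 The kernel coefficient system

From now on $\tau$ and the $\eta_x$ are taken over $R_0$.

**3.3.1 Lemma.** *For $x\le y$ and any positive system, the subspace $\eta_x\subset\eta_y$ maps onto the coinvariants $(\eta_y)_{U_y}\simeq\tau$.*

*Proof.* We have $K_y=T^+U_yU_y^-$, so the coinvariants are spanned by the images of the $\bar u\eta_x$ with $\bar u\in U_y^-$. If such an image is non-zero, then $\bar u\eta_x$ has non-zero $U_x$-invariants. By (2) and Lemma 2.1.1 it is then isomorphic to $\eta_x$. By multiplicity one it equals $\eta_x$. ∎

Fix a positive system and $T^+$-isomorphisms $(\eta_x)_{U_x}\simeq\tau$, and let $\lambda_x:\eta_x\to\tau$ be the resulting surjections. By the lemma, for $x\le y$ there is a unique $K_x$-map $\beta_{yx}:\eta_x\to\eta_y$ with $\lambda_y\beta_{yx}=\lambda_x$. It is an isomorphism onto the $\eta_x$-isotypic part. By uniqueness, these maps are transitive.

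**3.3.2** *Lifts.* Suppose that $g$ carries $(x,\eta_x)$ to $(x',\eta_{x'})$. A *lift of $g$ at $x$* is an isomorphism $A:\eta_x\to\eta_{x'}$ with $A\eta_x(h)=\eta_{x'}(ghg^{-1})A$ for $h\in K_x$. The lifts form a torsor under $R_0^\times$. The pairs $(g,A)$ with $g\in S_x$ form a central extension $\widehat S_x$ of $S_x$. It contains $K_x$ as a normal subgroup, through $h\mapsto(h,\eta_x(h))$. Put $\mathsf S_x=\widehat S_x/K_x$.

For $\nu\in N_\tau$ and $x\le y$, restriction along $\beta$ is a bijection from lifts at $y$ to lifts at $x$. Since $\mathcal A$ is contractible, $\nu$ has a compatible family of lifts at all facets, unique up to one scalar. These families form a central extension $\widehat N$ of $N_\tau$ by $R_0^\times$, containing $T^+$. Put $\mathsf N=\widehat N/T^+$. The stabilizer $\mathsf N_x$ of $x$ embeds in $\mathsf S_x$.

Let $\psi=\alpha+j\in\Psi$ vanish at $x$, and let $u\in U_\psi$. Choose $y\ge x$ with $\psi(y)>0$. The action of $u$ on $\eta_y$ preserves $\beta_{yx}\eta_x$, and so defines a lift $\hat u$ at $x$. By Lemma 3.3.1, this is the lift that acts trivially on $(\eta_x)_{U_x}$, for any positive system containing $\alpha$. So it is independent of $y$.

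Hence the $\hat u$ commute with the maps $\beta$ between facets of the wall, and $\widehat N$ permutes them. Since the wall is connected, for $v(a)=j$ the product $\hat u_\alpha(a)\hat u_{-\alpha}(-a^{-1})\hat u_\alpha(a)$ defines an element $\hat w_\alpha(a)\in\widehat N$.

**3.3.3 Proposition.** *There is a normal subgroup of $\widehat N$ that contains $T^+$ and all $\hat w_\alpha(a)$, and maps isomorphically onto $N^a$. The quotient $\widehat\Omega$ is a central extension of $\Omega$ by $R_0^\times$. It splits if $W_\tau=W(\Phi_\tau)$.*

*Proof. The torus.* Let $\delta$ be a point of the adjoint torus with coordinates in $\mu_{q-1}$. It acts trivially on $T^+$, since $(\mu_{q-1},\mathcal U)=1$. So there is a unique operator $\theta(\delta)$ on $\eta_x$ that implements its action on $K_x$ and is trivial on $(\eta_x)_{U_x}$.

These operators are multiplicative in $\delta$ and commute with $\beta$. By the third point of 2.1.2, they do not depend on the positive system. Therefore an element of $\widehat N$ above $w\in W$ conjugates $\theta(\delta)$ to $\theta({}^w\delta)$.

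We have $\widetilde T_0=\mathsf T\times T^+$, with $\mathsf T$ of order prime to $p$. Lift $\mathsf T$ through $\theta$ and its map to the adjoint torus. This lifts $\widetilde T_0$ to a normal subgroup $T_0'$ of $\widehat N$.

*Reflections.* We claim that, modulo $T'_0$, the element $\hat w_\alpha(a)$ depends only on $\psi=\alpha+v(a)$. Multiplying $a$ by an element of $\mathcal U$ changes it, in $\widehat S_x$, by an element of $K_x\cap\widetilde N=T^+$. For $\zeta\in\mu_{q-1}$, choose $\delta$ with $\alpha(\delta)=\zeta$. As operators,
$$\hat w_\alpha(\zeta a)=\theta(\delta)\,\hat w_\alpha(a)\,\theta(\delta)^{-1}=\theta(\delta\cdot{}^{s_\alpha}\delta^{-1})\,\hat w_\alpha(a)=\theta(\alpha^\vee(\zeta))\,\hat w_\alpha(a).$$
Since $w_\alpha(\zeta a)w_\alpha(a)^{-1}$ is an element of $\mathsf T$ above $\alpha^\vee(\zeta)$, the claim follows.

Write $\hat r_\psi\in\widehat N/T_0'$ for this class. It is an involution, because $\hat w_\alpha(-a)=\hat w_\alpha(a)^{-1}$. Conjugation by an element above $\nu$ sends it to $\hat r_{\nu\psi}$. In particular $\hat r_{-\psi}=\hat r_\psi$.

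So every reflection $r$ in the Coxeter group $N^a/\widetilde T_0$ has an involutive lift $\hat r$, compatibly with conjugation. If $rr'$ has finite order $l$, then $r(r'r)^{l-1}=r'$. The left side is a palindromic word, so it expresses $r'$ as an iterated conjugate. The same identity therefore holds for the lifts, which gives $(\hat r\hat r')^l=1$. Thus the lifts of the simple reflections generate a copy of $N^a/\widetilde T_0$. It contains every $\hat r$, so it is normal. Its preimage in $\widehat N$ is the required subgroup.

*Splitting.* If $W_\tau=W(\Phi_\tau)$, then $\Omega$ is generated by the $y(\varpi)$ with $y\in Y_d$. These centralize $T^+$, so they have lifts that commute with the maps $\lambda_x$. The commutator of two such lifts lies above an element of $\mu_m$, by (1), and acts by the identity. It therefore belongs to $T_0'$. Hence $\widehat\Omega$ is abelian, and it splits because $R_0^\times$ is divisible. ∎

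The proposition and 2.5.2 identify $\mathsf N$ with the subgroup $N_\tau^\flat\times_\Omega\widehat\Omega$ of $\widehat H$. Under this identification, $\hat w_\alpha(a)$ corresponds to $(w_\alpha(a),1)$.

For $\psi=\alpha+j\in\Psi$ vanishing at $x$ and $a\in k$, let $u_\psi(a)$ denote the class of $\hat u_\alpha([a]\varpi^j)$ in $\mathsf S_x$, where $[a]$ is the Teichmüller representative. We use the same symbol for the class of $u_\alpha(at^j)$ in $\widehat H_x/H_x^+$.

**3.3.4 Proposition.** *There is an isomorphism $\mathsf S_x\simeq\widehat H_x/H_x^+$ that is the identity on $\mathsf N_x$ and on the $u_\psi(a)$.*

*Proof.* By 2.3.3 and 2.5.3, both groups are generated by these elements. In both, the same relations hold:

- the $u_\psi$ are additive and satisfy Chevalley's commutator relations;
- $\mathsf N_x$ conjugates $u_\psi(a)$ to $u_{\nu\psi}(c_{\nu,\psi}a)$, with the same constants $c_{\nu,\psi}$;
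- $u_\psi(a)u_{-\psi}(-a^{-1})u_\psi(a)$ is the class $w_\psi(a)\in\mathsf N_x$ of $\hat w_\alpha([a]\varpi^j)$.

For the first point in $\mathsf S_x$, note that two non-opposite affine roots vanishing at $x$ are positive on some chamber $y\ge x$. Their lifts then come from the action of $S_x\cap K_y$ on $\eta_y$. Only integral roots occur in the commutator, by 2.5.1.

We follow Steinberg's argument [St16, §6] to show that these relations give a presentation of each group. Let $\mathsf S$ be the group they define. Fix a chamber $C\ge x$, and let $\mathsf U\subset\mathsf S$ be generated by the $u_\psi(k)$ with $\psi(C)>0$. By the commutator relations, $\mathsf U$ has at most $q^r$ elements, where $r$ is the number of these $\psi$. So it embeds in the reductive quotient of $\mathbf G$ at $x$, over either field, and it is the product of the $u_\psi(k)$ in any order.

We claim that $\mathsf S=\mathsf U\mathsf N_x\mathsf U$. The group $\mathsf N_x$ is generated by the stabilizer of the positive system, which normalizes $\mathsf U$, and by the $w=w_\psi(1)$ with $\psi$ simple. For $\nu\in\mathsf N_x$ we have $w\mathsf U\nu\subset\mathsf Uw\,u_\psi(k)\nu$. If $\nu^{-1}\psi>0$, this lies in $\mathsf U\mathsf N_x\mathsf U$. Otherwise, we reach the same conclusion by writing $u_\psi(a)\in u_{-\psi}(k)\,w_{-\psi}(-a^{-1})\,u_{-\psi}(k)$ for $a\ne0$. The claim follows.

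Both of our groups map to the reductive quotient, in which the images of $\mathsf U$ and $\mathsf N_x$ meet trivially. So if $u\nu u'$ maps to $1$ in either group, then $u^{-1}u'^{-1}=1$. It follows that $\nu=1$, since $\mathsf N_x$ embeds in both groups. ∎

### 3.4 Construction of the equivalence

**3.4.1** *Systems on the apartment.* Let $\mathcal C$ be the category of families $(M_x)$ of $R$-modules, indexed by the facets of $\mathcal A$, with the following structure.

1. An action of $\mathsf S_x$ on $M_x$, in which scalars act by their inverses.
2. An action of $\mathsf N$ on $\bigoplus M_x$ with $\nu M_x=M_{\nu x}$. It is compatible with the conjugation maps $\mathsf S_x\to\mathsf S_{\nu x}$, and agrees with the first action on $\mathsf N_x$.
3. Transitive maps $\gamma_{xy}:M_y\to M_x$ for $x\le y$. They commute with $\mathsf N$, and with $u_\psi(k)$ when $\psi(y)=0$. They identify $M_y$ with the vectors fixed by all $u_\psi(k)$ such that $\psi(x)=0<\psi(y)$.

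Here $\psi$ always runs over $\Psi$.

**3.4.2 Proposition.** *The functor $\mathcal V\mapsto(\mathrm{Hom}_{K_x}(\eta_x,\mathcal V_x))_x$ is an equivalence from Cartesian systems for $\widetilde G$ to $\mathcal C$.*

*Proof.* A pair $(g,A)$ acts by $\phi\mapsto g\phi A^{-1}$, and we put $\gamma_{xy}(\phi)=\partial\phi\beta_{yx}$. By (4) and Corollary 2.3.3(2), for every smooth $K_y$-module $X$, composition with $\beta_{yx}$ identifies $\mathrm{Hom}_{K_y}(\eta_y,X)$ with the invariants in $\mathrm{Hom}_{K_x}(\eta_x,X)$ of the $u_\psi(k)$ such that $\psi(x)=0<\psi(y)$. So the last condition in 3.4.1 says exactly that $\partial$ is bijective on $\eta_y$-isotypic parts. By equivariance, this is the Cartesian property.

We construct a quasi-inverse. Let $M\in\mathcal C$ and put $X_x=\eta_x\otimes M_x$. Suppose that $h$ carries $(x,\eta_x)$ to $(x',\eta_{x'})$. By Corollary 2.3.3(4) and the first two axioms, a pair $(h,A)$ defines a map $M_x\to M_{x'}$, compatibly with composition. Its tensor product with $A$ does not depend on $A$. So $h$ defines a map $X_x\to X_{x'}$.

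Let $\mathcal V_\sigma$ be generated by symbols $[g,f]$, linear in $f$, where $x\subset\mathcal A$, $gx=\sigma$ and $f\in X_x$. We impose the relations $[gh,f]=[g,hf]$ for $h$ as above. Then $\widetilde G$ acts, and $\mathcal V_\sigma$ is the direct sum of its isotypic parts for $\xi\in\Xi_\sigma$. The $\eta_x$-isotypic part of $\mathcal V_x$ is $X_x$.

For $x\le y$, the map
$$\beta_{yx}(f)\otimes m\longmapsto f\otimes\gamma_{xy}(m)\in X_x$$
is $(S_x\cap K_y)$-equivariant. By (4), it extends uniquely to a $K_y$-map $\partial:X_y\to\mathcal V_x$. By uniqueness, these maps commute with $N_\tau$, and with $U_\psi$ when $\psi\in\Psi$ and $\psi(y)=0$. By Corollary 2.3.3(3) and (4), the formula $\partial[g,f]=g\,\partial f$ therefore gives well-defined equivariant face maps.

For $x\le y\le z$, the two maps $X_z\to\mathcal V_x$ are $K_z$-equivariant. They agree on $\beta_{zx}\eta_x\otimes M_z$, which generates $X_z$. So the face maps are transitive.

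By construction, the functor sends $\mathcal V$ back to $M$, so $\mathcal V$ is Cartesian by the first paragraph. Conversely, if $M$ comes from a Cartesian system, then $[g,f\otimes\phi]\mapsto g\phi(f)$ is a natural isomorphism from $\mathcal V$ to that system. ∎

**3.4.3** *Proof of Theorem 3.1.1.* Propositions 3.2.1 and 3.4.2 give an equivalence
$$\mathrm{Rep}^\tau_R(\widetilde G)\to\mathcal C,\qquad V\mapsto(\mathrm{Hom}_{K_x}(\eta_x,V))_x.$$

By 2.5.3, the proofs of these propositions also apply to $\widehat H$ acting on $\Sigma$. One takes trivial representations in place of the $\eta_x$, and $X_x=M_x$. By Proposition 3.3.4, the category of systems on the apartment that arises is again $\mathcal C$. So $V'\mapsto(V'^{H_x^+})_x$ is an equivalence $\mathrm{Rep}^0_R(\widehat H)\to\mathcal C$.

Let $\mathcal I$ be the composite of this equivalence with a quasi-inverse of the first. On both sides $\mu_m$ acts through $\mathsf N$, so $\mathcal I$ commutes with it. The two compactly induced representations in the theorem both corepresent the functor $M\mapsto\mathrm{Hom}_{\mathsf S_x}(\rho,M_x)$, so they correspond. The last assertion follows from 2.5.2 and Proposition 3.3.3. ∎

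## 4. Sample applications

### 4.1 The local Shimura correspondence in $p$-power degree

Suppose that $n$ is a power of $p$ and that $\tau$ is basic. The root datum of $\mathbf H$ is then dual to that of the dual group of $\widetilde G$, as defined in [GG18]. For example, the double cover of $\mathrm{Sp}_{2r}$ over a $2$-adic field gives $\mathbf H=\mathrm{SO}_{2r+1}$. We fix a splitting of $\widehat\Omega$, which makes each $\eta_x$ a representation of $S_x$.

**4.1.1 Corollary.** *For every commutative $\overline{\mathbb Z}[\frac1p]$-algebra $R$, we have $\mathrm{Rep}^\tau_R(\widetilde G)\simeq\mathrm{Rep}^0_R(\mathbf H(E))$. Moreover:*

1. *For $R=\overline{\mathbb Z}[\frac1p]$, this category is a block.*
2. *The representation $\eta_0$ extends to the preimage of $\mathbf G(\mathcal O)$. The Hecke algebra of this extension over $R$ is the spherical Hecke algebra of $\mathbf H(E)$.*
3. *Let $R=\mathbb C$ and let $x$ be a vertex for $\mathbf H$. If $\rho$ is an irreducible representation of $H_x/H_x^+$ whose restriction to the parahoric subgroup is cuspidal, then $\mathrm{ind}_{S_x}^{\widetilde G}(\eta_x\otimes\rho)$ is irreducible and supercuspidal.*
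4. *For $R=\overline{\mathbb F}_\ell$ with $\ell\ne p$, the $\tau$-component of the Hecke algebra of any open pro-$p$-subgroup of $\widetilde G$ is finite over its center, which is a finitely generated algebra.*

*Proof.* The equivalence is Theorem 3.1.1. The depth-zero category over $\overline{\mathbb Z}[\frac1p]$ of a quasi-split tamely ramified group is indecomposable [DL22], which gives 1. For 2, all roots are integral, so $S_0=\widetilde G_0$, and we take $\rho$ trivial.

In 3, the representation $\mathrm{ind}_{H_x}^H\rho$ is irreducible [MP96, Prop. 6.6]. So is its image, which has compactly supported matrix coefficients.

In 4, the algebra is the endomorphism ring of a finitely generated projective object, up to passing to the opposite ring. It is therefore a corner of a matrix algebra over a Hecke algebra of $\mathbf H(E)$. Such Hecke algebras are finite over their centers, which are finitely generated [DHKM24], and these properties pass to corners. ∎

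### 4.2 Principal series over $\overline{\mathbb Z}[\frac1p]$

We return to arbitrary $n$ and $\tau$. The following is a form of Jacquet's lemma that needs no admissibility assumption.

**4.2.1 Proposition.** *For every chamber $C\subset\mathcal A$ and every $V\in\mathrm{Rep}_R(\widetilde G)$, passing to coinvariants gives a bijection*
$$j_C:\mathrm{Hom}_{K_C}(\eta_C,V)\to\mathrm{Hom}_{T^+}(\tau,V_U).$$

*Proof.* Put $M_x=\mathrm{Hom}_{K_x}(\eta_x,V)$. Let $C$ and $C'$ be adjacent along $z$, in the wall of an affine root $\psi$ with positive gradient, and with $\psi(C')>0$.

If $\psi\notin\Psi$, then $M_C=M_z=M_{C'}$. Otherwise $M_C$ and $M_{C'}$ are the invariants in $M_z$ of $u_{-\psi}(k)$ and $u_\psi(k)$. These two groups generate a quotient of $\mathrm{SL}_2(k)$, so averaging over $u_\psi(k)$ is a bijection $M_C\to M_{C'}$ [HL94, Thm. 2.4].

In both cases we obtain a bijection $\phi\mapsto\phi'$. By Lemma 3.3.1 and the characterization of $\hat u$ in 3.3.2, it satisfies
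$$j_{C'}(\phi')=j_C(\phi),\qquad \phi'(\eta_{C'}^{U_{C'}})=e_{U_{C'}}\phi(\eta_C^{U_C}).$$

Suppose that $j_C(\phi)=0$. Then $e_{U_D}$ kills $\phi(\eta_C^{U_C})$, where $D$ is a sufficiently dominant translate of $C$. Following a minimal gallery from $C$ to $D$, we see that $\phi$ has image $0$ in $M_D$. So $\phi=0$.

Conversely, any $T^+$-map $\tau\to V_U$ lifts to a map $\tau\to V^{U_D^-}$ for some chamber $D$. By Lemma 2.1.1, only its $\eta_D$-isotypic component survives in $V_U$, so the given map lies in the image of $j_D$. That image does not depend on the chamber. ∎

**4.2.2 Corollary.** *For a cover of any degree, parabolic induction from $\widetilde TU$ preserves finite generation and projectivity over $R$.*

*Proof.* Every irreducible representation of $T^+$ is genuine for some quotient of the cover. Apply the proposition to its dual and to $V=C_c^\infty(\widetilde G,R)$. This identifies $\mathrm{Ind}_{\widetilde TU}^{\widetilde G}(\mathrm{ind}_{T^+}^{\widetilde T}\tau)$ with $\mathrm{ind}_{K_C}^{\widetilde G}\eta_C$, which is finitely generated and projective. The $\mathrm{ind}_{T^+}^{\widetilde T}\tau$ are projective generators of $\mathrm{Rep}_R(\widetilde T)$, and parabolic induction is exact and commutes with direct sums. ∎
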